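\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\title{Local times along increasing barriers and the limit law\\ for the longest increasing subsequence of a random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much local time a typical price path can collect along an increasing barrier chosen with hindsight. For barriers with values in $2^{-n}\Z$, the maximum is asymptotic to $n^{3/2}$ times the largest rise of the path times a universal constant. We express this constant through a Gaussian variational problem and an ordinary differential equation. We deduce the scaling limit of the length of the longest increasing subsequence of a random walk, both for integer and for continuous steps.
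\end{abstract}

\section{Introduction}

This paper studies pathwise local times along moving barriers. Perkowski and Pr\"omel~\cite{PP} constructed the local time of a typical price path $S$ in the sense of Vovk~\cite{Vo}, and they proved a Tanaka formula which holds for all constant levels at once. We can therefore add up local time along a step function $b$, even if $b$ is selected after the path has been observed. For increasing $b$, the result $L_T(S,b)$ differs by a bounded amount from the gain $\int_0^T\1_{\{S_t<b(t)\}}\dd S_t$ obtained by holding the asset below the barrier. We maximize over all increasing $b$ with values in $2^{-n}\Z$, a class which does not refer to any clock, and show that typical price paths satisfy
\[
 \lim_{n\to\infty}n^{-3/2}\sup_bL_T(S,b)=\frac{\beta^2z_*}{8}\max_{0\le s\le t\le T}(S_t-S_s).
\]
Here $\beta$ is the growth constant of a maximization problem for curves in planar white noise, and $z_*\approx2.57$ is the explosion point of the solution to $z^2g''=g^3$, $g(0)=0$, $g'(0)=1$.

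The discrete counterpart of this maximum is the length $\Lambda_n$ of the longest weakly increasing subsequence of a centered random walk with $n$ steps. Assuming eight moments, we prove that $\Lambda_n/(\sqrt n(\log n)^{3/2})$ converges in law if the steps are integers. If they have a density which is bounded below on some interval, then $\Lambda_n/(\sqrt n(\log n)^{3/4})$ converges in law. In both cases the limit is a constant multiple of $\max_{t\le1}|B_t|$ for a Brownian motion $B$. We identify the constants, and in the second case the constant does not depend on the distribution of the steps.

The study of $\Lambda_n$ was begun by Angel, Balka and Peres~\cite{ABP}. They proved $\E\Lambda_n\le n^{1/2+o(1)}$, obtained $\E\Lambda_n\ge c\sqrt n\log n$ for the simple random walk, and posed the problem of closing the gap. Simulations with continuous steps led Mendon\c{c}a~\cite{Me} to conjecture growth of order $\sqrt n\log n$ with a universal limit law, for which a Gumbel distribution was suggested in~\cite{MSH}. Our theorem confirms the universality, but with another normalization and another law. As far as we know, no limit theorem for $\Lambda_n$ was available. In continuous time the closest work is that of Bass and Burdzy~\cite{BB1,BB2}, who show that the supremum of Brownian local times over a ball of $\alpha$-H\"older curves is finite for $\alpha>1/2$ and infinite for $\alpha<1/2$.

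Our main tool is a Tanaka formula which compares a barrier with its refinement. It shows that the gain from refining is a white noise integral, up to a small error. As the mesh decreases, the amount of local time collected per unit of height then evolves like a controlled diffusion, and the value of the control problem gives the constant.

The Gaussian problem goes back to Leighton and Shor~\cite{LS}. The existence of its growth constant, in a penalized form, is due to Otto, Palmieri and Wagner~\cite{OPW}; see also~\cite{OP}. Isoperimetric and matching problems are related to it in~\cite{COP,COPW}. The white noise which we extract from the Brownian path is that of A\"id\'ekon, Hu and Shi~\cite{AHS}.

\subsubsection*{Plan of the paper}

Section~\ref{sec:aux} treats the Gaussian problem and the control problem. Section~\ref{sec:bm} contains the limit theorem for Brownian local times. In Section~\ref{sec:appl} we derive the results for typical price paths (Theorem~\ref{thm:typical}) and for random walks (Theorem~\ref{thm:lis}).

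\section{Two auxiliary problems}\label{sec:aux}

Throughout, $\theta\in\{1/2,1\}$, ``increasing'' is meant in the weak sense, and $c,C$ are positive constants which may change from line to line. We write $\|\cdot\|_p$ for the norm of $L^p(\P)$. Standard facts about Brownian motion and its local times can be found in~\cite{RY}.

\subsection{Curves in white noise}

Given a white noise on $[0,1]\times\R$, let $W(\phi)$ be the signed integral of the noise between the horizontal axis and the graph of $\phi$. This is a centered Gaussian field with $W(0)=0$ and $\E(W(\phi)-W(\psi))^2=\int_0^1|\phi-\psi|$. In particular, $W(\psi+\cdot)-W(\psi)$ has the law of $W$.

Let $\cP_q$ consist of the continuous functions which vanish at $0$ and $1$ and are affine on the dyadic intervals of length $2^{-q}$. Set
\[
 D(\phi)=\int_0^1(\phi')^2,\qquad M_q(d)=\max\{W(\phi):\phi\in\cP_q,\ D(\phi)\le d\},\qquad m_q=\E M_q(1).
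\]
By scaling and Gaussian concentration,
\begin{equation}\label{eq:conc}
 \P\big(|d^{-1/4}M_q(d)-m_q|>s\big)\le2e^{-s^2/2}.
\end{equation}
The next lemma is a variant of the results in~\cite{LS,OPW}. We include a proof of the form that we need.

\begin{lemma}\label{lem:gauss}
The limit $\beta:=2\lim_qq^{-3/4}m_q$ exists in $(0,\infty)$. For every $\varepsilon>0$ there is $c>0$ such that for large $q$, with probability at least $1-\exp(-cq^{3/2})$,
\[
 |2M_q(d)-\beta q^{3/4}d^{1/4}|\le\varepsilon q^{3/4}d^{1/4}\qquad\text{for all }d\in[1,e^{q^2}].
\]
\end{lemma}

\begin{proof}
Let $n=q+q'$ and $N=2^q$. Each $\phi\in\cP_n$ has the form $\psi+N^{-1}\sum_{i<N}\phi_i(N\cdot-i)$, where $\psi\in\cP_q$ and the $\phi_i\in\cP_{q'}$ are extended by zero. Then
\[
 D(\phi)=D(\psi)+\frac1N\sum_iD(\phi_i),\qquad W(\phi)=W(\psi)+\frac1N\sum_iW^{i,\psi}(\phi_i).
\]
For fixed $\psi$ the $W^{i,\psi}$ are independent copies of $W$, and $W^{i,\psi}$ depends on $\psi$ only through its values at two nodes.

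Suppose that $D(\phi)\le1$, and obtain $\hat\psi$ by rounding the nodal values of $\psi$ to multiples of $16^{-n}$. Since $\cP_n$ has dimension less than $2^n$, Dudley's entropy bound gives $m_n\le C2^{n/2}$. It also shows that replacing $W^{i,\psi}$ by $W^{i,\hat\psi}$ causes an error whose supremum over $\phi$ has bounded expectation. Round $D(\psi)$ and $D(\phi_i)\le N$ up to positive multiples $d$ and $d_i$ of $16^{-n}$. Only $2^{Cn}$ different maxima $M_q(d)$ and $M_{q'}^{i,\hat\psi}(d_i)$ occur. By~\eqref{eq:conc} they are bounded by $d^{1/4}(m_q+Y)$ and $d_i^{1/4}(m_{q'}+Y)$, with one random variable $Y\ge0$ of mean at most $C\sqrt n$. As $d+N^{-1}\sum d_i\le1+2\cdot16^{-n}$, H\"older's inequality yields
\[
 m_n\le(m_q^{4/3}+m_{q'}^{4/3})^{3/4}+C\sqrt n.
\]
Taking $q=q'$ and using monotonicity we get $m_q\le Cq^{3/4}$. Hence $m_n^{4/3}\le m_q^{4/3}+m_{q'}^{4/3}+Cn^{3/4}$, and $m_q^{4/3}/q$ converges by the subadditivity theorem of de Bruijn and Erd\H{o}s~\cite{BE}.

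To see that $\beta>0$, let $\mathcal T_0=\{0\}$, and let $\mathcal T_{j+1}\subset\cP_{6(j+1)}$ consist of the functions above with $N=64$, $\psi(x)=\pm\min(x,1-x)$ and $\phi_i\in\mathcal T_j$. On $\mathcal T_j$ we have $D=j$ and $|\phi|\le1$, so $Y_j=\max_{\mathcal T_j}W$ has variance at most one. The identity $2\max(a,b)=a+b+|a-b|$ gives
\[
 \E Y_{j+1}\ge\E Y_j+\tfrac12\big(\E|W(\psi)-W(-\psi)|-\tfrac28\big)=\E Y_j+\tfrac12\big(\pi^{-1/2}-\tfrac14\big).
\]
Thus $j^{1/4}m_{6j}\ge j/8$. The last assertion follows from~\eqref{eq:conc} on a geometric grid of $O(q^2)$ values of $d$, and from monotonicity in $d$.
\end{proof}

\subsection{A control problem}

For $x>0$ and a bounded, progressively measurable $\sigma\ge0$ let
\[
 X_t=x+\beta\int_0^t\sqrt{\sigma_s}\dd s+\int_0^t\sigma_s\dd B_s.
\]
Taking the supremum over all $\sigma$ for which $X\ge0$, we define
\begin{equation}\label{eq:kappa}
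 u(t,x)=\sup_\sigma\E X_t^\theta,\qquad\kappa_\theta=\lim_{x\downarrow0}u(1,x).
\end{equation}
By rescaling, $\kappa_\theta/\beta^{2\theta}$ does not depend on $\beta$. We write
\[
 \cL^\sigma f=\beta\sqrt\sigma f'+\tfrac12\sigma^2f'',\qquad
 \cH(y,\lambda)=\sup_{\sigma\ge0}\big(\beta\sqrt\sigma y-\tfrac12\sigma^2\lambda\big)=\tfrac34(\beta y)^{4/3}(2\lambda)^{-1/3}.
\]
The function $u$ is increasing in both variables. It is concave in $x$ because $\sqrt\sigma$ is concave, and $u(\lambda t,\lambda^{3/2}x)=\lambda^{3\theta/2}u(t,x)$.

Let $t\le2$ and $m=\E X_t$. The martingale part $Y$ of $X$ satisfies $\E|Y_t|\le2m$. The inequalities of H\"older and Burkholder--Davis--Gundy, together with Doob's weak $L^1$ inequality, give $m-x\le C\E\langle Y\rangle_t^{1/4}\le C\sqrt m$. Therefore
\begin{equation}\label{eq:growth}
 0\le u(t,x)-x\1_{\{\theta=1\}}\le C\sqrt{1+x},\qquad t\le2.
\end{equation}
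In particular $u$ is continuous for $t,x>0$, and $\kappa_\theta<\infty$. The feedback $\sigma=(\beta X)^{2/3}$ turns $X$ into $\beta^2/27$ times the cube of a five-dimensional Bessel process. Stopping it at a high level shows that $\kappa_\theta>0$.

\begin{lemma}\label{lem:test}
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there is a smooth $v$ on $[0,1]\times[0,\infty)$ with $v(1,0)\le\kappa_\theta+\varepsilon$ such that, for some $c,C$ and some function $a$,
\begin{gather*}
 0\le v_x\le C,\qquad v_{xx}\le-c(1+x)^{-3/2},\qquad|v(t,x)-a(t)x|\le C\sqrt{1+x},\\
 v(0,x)\ge x^\theta+c(1+x),\qquad v_t\ge\cH(v_x,-v_{xx})+c(1+x).
\end{gather*}
\item[(ii)] Let $T\in(0,1)$, $0<a<\kappa_\theta T^{3\theta/2}$ and $x_0>0$. There are a smooth $v$ on $[0,1]\times[0,\infty)$, a compact interval $J\subset(0,\infty)$ and $A\ge1$ with the following properties. The function $v$ is negative for $x$ outside a compact subset of the interior of $J$. On $J$ we have $v(0,x)<x^\theta$ and $v_t<\max_{1/A\le\sigma\le A}\cL^\sigma v$. Finally, $v(t,x_0)>a$ for $t\in[T,1]$.
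\end{enumerate}
\end{lemma}

\begin{proof}
(i) We mollify, as in~\cite{Kr}. Let $u^\delta$ be a smooth average of the shifts $u(t+s,x+y)$ over $s,y\in[\delta,2\delta]$. Use a constant control $\sigma$ until a short time has passed or $X$ has moved by $\delta/2$, and continue almost optimally. The resulting dynamic programming inequality holds for each shift, and hence for $u^\delta$. It\^o's formula gives $u_t^\delta\ge\cL^\sigma u^\delta$ for every $\sigma$. For large $C_0$, the function $w=e^{C_0t}(1+x+\sqrt{1+x})$ satisfies $w_t\ge\cL^\sigma w+1+x$ for every $\sigma$, because $\cH(w_x,-w_{xx})\le Ce^{C_0t}\sqrt{1+x}$. By concavity, scaling and~\eqref{eq:growth}, we can take $v=u^\delta+\delta w$ with small $\delta$.

(ii) Choose an admissible control for the initial value $x_0/2$ with $\E X_T^\theta>a$, and set it to zero after $T$. Now start from $x_0$ and use $\sigma\vee A^{-1}$. For large $A$ and $M$ the new process stays in $[x_0/4,M-1]$ up to time one with probability close to one. Let $\Psi\in C_c^\infty(0,M)$ satisfy $0\le\Psi\le x^\theta$, with equality on that interval. Consider the problem with payoff $\Psi$, controls in $[1/A,A]$, and killing at $0$ and $M$. For large $A$ and $M$, its value function satisfies $v^0(t,x_0)>a$ on $[T,1]$.

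This problem is uniformly parabolic. So $v^0$ is continuous up to the boundary, vanishes for $x\in\{0,M\}$, and is a $C^{1,2}$ solution of $v_t^0=\max_\sigma\cL^\sigma v^0$ in the interior \cite[Theorem~IV.4.1]{FS}. Extend it by zero in $x$. For $0<\delta'\ll\delta\ll1$, a sufficiently fine mollification of $v^0(t+\delta',x)-\delta(1+t)$ has the required properties.
\end{proof}

For $\theta=1$ the control problem can be solved. The equation $z^2g''=g^3$ has a solution $g(z)=z+z^3/6+z^5/40+\cdots$, an odd power series with positive coefficients. It explodes at a finite point $z_*$, since $g\ge z^3/6$ implies $g''\ge cg^{7/3}$.

\begin{proposition}\label{prop:explicit}
We have $\kappa_1=\beta^2z_*/4$.
\end{proposition}

\begin{proof}
For $y>1$ put $U(t,y)=\frac14\beta^2t^{3/2}y\,g(z_*/y)$. This function is strictly convex in $y$ and decreases from $\infty$ to $\frac14\beta^2z_*t^{3/2}$. The equation for $g$ says that $U_t=\cH(y,1/U_{yy})$. Hence $V(t,x)=\min_{y>1}(U(t,y)+xy)$ is a smooth solution of $V_t=\cH(V_x,-V_{xx})$ for $t,x>0$. Moreover $V\ge x$, $V(0+,x)=x$, $V(1,0+)=\beta^2z_*/4$, and $V(1,x)-x=o(x)$ as $x\to\infty$. It\^o's formula, applied to small positive shifts of $V$, gives $u\le V$.

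Conversely, use the maximizing feedback $\sigma^{3/2}=\beta yU_{yy}/2$, where $x=-U_y$. Switch it off at the first time $\tau$ at which $X$ reaches $\delta$ or $M$ or the time reaches $1-\varepsilon$. Then $V(1,x)=\E V(1-\tau,X_\tau)$, and so $\P(X_\tau=M)\le V(1,x)/M$. The power series shows that $\sigma^{3/2}/x\to3\beta/2$ as $x\to0$, uniformly in $t\in[\varepsilon,1]$. Thus $\cL^\sigma\log x\ge0$ near zero, and $\E\log X_\tau$ is bounded below uniformly in $\delta$. Consequently $\P(X_\tau=\delta)\to0$ as $\delta\to0$. Letting $\delta\to0$, $\varepsilon\to0$ and $M\to\infty$ in this order, we obtain $\E X_\tau\to V(1,x)$.
\end{proof}

\section{Brownian local times along increasing barriers}\label{sec:bm}

Let $B$ be a Brownian motion, started at zero unless we say otherwise. Let $\ell_t^x$ be its occupation density, $\ell^x[s,t]=\ell_t^x-\ell_s^x$, and $\gamma_x(y)=\inf\{t\ge0:\ell_t^x>y\}$. For an interval $I$ define
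\[
 \Gamma_j(I,[s,t])=\sup\sum_{x\in I\cap2^{-j}\Z}2^{-j}\big(2^j\ell^x[t_x,t_{x+2^{-j}}]\big)^\theta,
\]
where the supremum runs over increasing families $(t_x)$ in $[s,t]$. This quantity is increasing and subadditive in the time interval. For $\theta=1$ it is the largest local time that an increasing barrier can collect at the levels $I\cap2^{-j}\Z$.

\subsection{A Tanaka formula across scales}

For an integer $r\ge0$, the \emph{box of length $r$} is the strip $[0,1)$ during the time interval $[0,\gamma_0(r)]$. Its value is $G_j(r)=\Gamma_j([0,1),[0,\gamma_0(r)])$, and $G_0(r)=r^\theta$.

The length describes a box only up to fluctuations of order $r^{1/2}$, whereas we have to detect gains of order $r^{1/3}$. We therefore introduce the corrected length
\[
 \eta^*(r)=\ell^1_{\gamma_0(r)}-2\int_0^\infty\1_{\{0<B_t<1,\ \ell_t^0\le rB_t\}}\dd B_t,
\]
and we let $\eta(r)\ge0$ be the nearest point to $\eta^*(r)$ in $[r-r^{3/5},r+r^{3/5}]$.

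Let $0\le x\le x'\le x+1$. By the Ray--Knight theorem, the time spent in $[x,x']$ before $\gamma_x(y)$ has $L^p$ norm at most $C_p(1+y)$. Tanaka's formula and the Burkholder--Davis--Gundy inequality then give, for every $p$,
\begin{equation}\label{eq:flat}
 \Big\|\sup_{t\le\gamma_x(y)}|\ell_t^{x'}-\ell_t^x|\Big\|_p\le C_p\sqrt{1+y}.
\end{equation}
In the same way $\|\eta^*(r)-r\|_p\le C_p\sqrt r$. As this holds for all $p$, also $\|\eta^*(r)-\eta(r)\|_p\le C_p$.

Let $N=2^q$, $x_i=i/N$ and $I_i=[x_i,x_{i+1})$ for $0\le i<N$. Integers $0\le y\le y'$ specify a \emph{subbox}, namely the strip $I_i$ during $[\gamma_{x_i}(y/N),\gamma_{x_i}(y'/N)]$. After Brownian scaling this is a box of length $y'-y$. We denote the corresponding copies of $G_j$, $\eta^*$ and $\eta$ by $G_j^i(y,y')$, $\eta^{*i}(y,y')$ and $\eta^i(y,y')$.

These families are \emph{independent for different $i$}. Indeed, the $i$-th family is a function of the path obtained by deleting the time which $B$ spends outside $I_i$. By Tanaka's formula, that path is the two-sided Skorokhod reflection of the Dambis--Dubins--Schwarz Brownian motion of $\int\1_{I_i}(B)\dd B$. These Brownian motions are independent by Knight's theorem.

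A \emph{schedule} is a sequence $0=t_0\le\dots\le t_N=\gamma_0(r)$. Its \emph{profile} is the function $\phi\in\cP_q$ with $\phi(x_i)=\ell^0_{t_i}-rx_i$, and $\phi_i'$ denotes the slope of $\phi$ on $I_i$. Subboxes $(y_i,y_i')$ \emph{fit} the schedule if
\[
 |y_i-N\ell^{x_i}_{t_i}|\le1,\qquad|y_i'-N\ell^{x_i}_{t_{i+1}}|\le1,\qquad0\le i<N.
\]
By definition, $G_{j+q}(r)$ is the maximum of $\sum_i\Gamma_{j+q}(I_i,[t_i,t_{i+1}])$ over all schedules. Rounding the local times outwards produces fitting subboxes for which this sum is at most $N^{-1}\sum_iG_j^i(y_i,y_i')$. Rounding them inwards gives the opposite inequality, provided that $y_i\le y_i'$.

Given a large parameter $R$, we say that an event holds \emph{with overwhelming probability} if its complement has probability $O(R^{-A})$ for every $A$, uniformly in the other parameters.

\begin{proposition}\label{prop:tanaka}
Let $0\le r\le R$ be an integer and $R^{1/500}\le N\le R^{1/50}$. On an extension of the probability space there is a copy $W^r$ of $W$ such that the following holds with overwhelming probability. For every schedule and all fitting subboxes we have $y_i'\le3NR$, and the numbers $\Delta_i=\eta^i(y_i,y_i')-\eta(r)$ satisfy
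\begin{align}
 |y_i'-y_i-r-\phi_i'|+|\Delta_i-\phi_i'|&\le R^{3/5},\label{eq:slope}\\
 \Big|\frac1N\sum_i\Delta_i-2W^r(\phi)\Big|&\le R^{3/10}.\label{eq:drift}
\end{align}
\end{proposition}

\begin{proof}
We repeatedly use a consequence of Markov's inequality: if $R^{O(1)}$ random variables have $L^p$ norms at most $C_ps$ for every $p$, then with overwhelming probability all of them are bounded by $Ns$.

By~\eqref{eq:flat} we may thus assume that $|\ell_t^{x_i}-\ell_t^0|\le N\sqrt R$ for all $i$ and $t\le\gamma_0(r)$. This gives $y_i'\le3NR$ and $y_i'-y_i=r+\phi_i'+O(N^2\sqrt R)$. For all subboxes with $y'\le3NR$ we may also assume
\[
 |\eta^{*i}(y,y')-(y'-y)|\le N^2\sqrt R,\qquad|\eta^{*i}(y,y')-\eta^i(y,y')|\le N,
\]
and likewise for the large box. This proves~\eqref{eq:slope}.

Fix a subbox with time interval $[s,s']$. Let $\psi$ be affine on $I_i$, with boundary values $y/N$ and $y'/N$. Since $B_s=x_i$, Tanaka's formula gives $\ell_s^{x_{i+1}}=y/N+2\int_0^s\1_{I_i}(B)\dd B$. Inserting this into the definition of $\eta^{*i}$, we find
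\begin{equation}\label{eq:exact}
 \frac{\eta^{*i}(y,y')}N=\ell_{s'}^{x_{i+1}}-\frac yN-2J_i(y,y'),\qquad
 J_i(y,y')=\int_0^\infty\1_{\{B_t\in I_i,\ \ell_t^{x_i}\le\psi(B_t)\}}\dd B_t.
\end{equation}
For fitting subboxes, both $s_i'$ and $t_{i+1}$ lie between $\gamma_{x_i}((y_i'-2)/N)$ and $\gamma_{x_i}((y_i'+1)/N)$. By~\eqref{eq:flat} and the strong Markov property, we may assume that $\ell^{x_{i+1}}$ grows by at most $N$ on every such interval. So the boundary terms in~\eqref{eq:exact} telescope, and
\begin{equation}\label{eq:telescope}
 \frac1N\sum_i\eta^i(y_i,y_i')=\ell^1_{\gamma_0(r)}-2\sum_iJ_i(y_i,y_i')+O(N^2).
\end{equation}

Following~\cite{AHS}, consider for $f\in L^2([0,1]\times\R_+)$ the integral $\int_0^\infty\1_{(0,1)}(B_t)f(B_t,\ell_t^{B_t})\dd B_t$. By the occupation formula its total quadratic variation is the deterministic number $\iint f^2$. So these integrals define a white noise. Extend it independently to negative heights, and let $W$ be the associated field.

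Let $W_i(a,a')$ be the integral of this noise over the trapezoid with base $I_i$ and heights $a,a'\ge0$. The difference $J_i(y,y')-W_i(y/N,y'/N)$ is a stochastic integral with total quadratic variation
\[
 \int_{I_i}\big|\ell^x_{\gamma_{x_i}(\psi(x))}-\psi(x)\big|\dd x.
\]
By~\eqref{eq:flat} the difference has $L^p$ norm at most $C_pR^{1/4}$, so we may assume that it is bounded by $NR^{1/4}$ for all subboxes under consideration. In the same way, the integral in the definition of $\eta^*(r)$ equals $W(r\,\mathrm{id})+O(NR^{1/4})$.

Finally, $W_i$ is a Gaussian field whose increments have variance at most the distance between the parameters. By its modulus of continuity on $[0,3R]^2$, with overwhelming probability it changes by at most $NR^{1/4}$ whenever the heights change by $O(N\sqrt R)$. We apply this to replace $y_i/N$ and $y_i'/N$ by $\ell^0_{t_i}$ and $\ell^0_{t_{i+1}}$, and get
\[
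 \sum_iJ_i(y_i,y_i')=W(r\,\mathrm{id}+\phi)+O(N^2R^{1/4}).
\]
Now~\eqref{eq:drift} follows from~\eqref{eq:telescope}, with $W^r(\phi)=W(r\,\mathrm{id})-W(r\,\mathrm{id}+\phi)$.
\end{proof}

By Lemma~\ref{lem:gauss}, slopes with mean square $q\sigma^2$ can produce a gain of about $q\beta\sqrt\sigma$ in~\eqref{eq:drift}, and no more. This explains the generator $\cL^\sigma$. To iterate this observation we have to prevent the random errors from accumulating. From now on we fix $p=10^5$.

\begin{lemma}\label{lem:average}
If $Y_1,\dots,Y_m\ge0$ are independent and $\|Y_i\|_p\le s$, then
\[
 \Big\|\Big(\sum_iY_i-m^{1+2/p}s\Big)^+\Big\|_p\le Cm^{1/p}s.
\]
\end{lemma}

\begin{proof}
The positive part is at most $\sum_iY_i\1_{\{Y_i>m^{2/p}s\}}$. Each summand has mean at most $s/m$, so the claim follows from Rosenthal's inequality for nonnegative variables.
\end{proof}

In the next two subsections $k$ is large, $K=k^{3/2}$, and $\bar G_j=K^{1-\theta}G_j$. For a function $v$ from Lemma~\ref{lem:test} we write
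\[
 V_j(z)=Kv(j/k,z/K),\qquad0\le j\le k.
\]
Call $q$ an \emph{allowed step} if $k^{1/100}\le2^q\le k^{1/50}$. For large $k$, every integer $j\ge\sqrt k$ is a sum of allowed steps.

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
For every integer $r\ge0$, almost surely $\limsup_kk^{-3\theta/2}G_k(r)\le\kappa_\theta$.
\end{proposition}

\begin{proof}
Take $v$ from Lemma~\ref{lem:test}(i). We show by induction along allowed steps that
\begin{equation}\label{eq:hypU}
 \big\|\big(\bar G_j(r)-V_j(\eta(r))\big)^+\big\|_p\le1\qquad\text{for all integers }0\le r\le k^5.
\end{equation}
For $j=k$ this implies the proposition, by the Borel--Cantelli lemma. For $j=0$ the left hand side vanishes, because $\bar G_0(r)\le V_0(r)-c(K+r)$ and $|\eta(r)-r|\le r^{3/5}$. Assume~\eqref{eq:hypU}, let $q$ be allowed with $j+q\le k$, and put $N=2^q$. In the first two steps $r\le k^4$, $R=K+r$ and $\eta=\eta(r)$. Note that $R/k\ge R^{1/3}$.

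\emph{Step 1.} We claim that with overwhelming probability, for all schedules and fitting subboxes,
\begin{equation}\label{eq:bellman}
 \frac1N\sum_iV_j(\eta+\Delta_i)\le V_{j+q}(\eta)-\frac{2R}k.
\end{equation}
Define $\sigma$ by $q\sigma^2=N^{-1}\sum\Delta_i^2$. By~\eqref{eq:slope} we have $D(\phi)^{1/2}\le\sqrt q\sigma+R^{3/5}$, and also $D(\phi)\le(Nr)^2\le e^{q^2}$. For any fixed $\delta>0$, Lemma~\ref{lem:gauss} and~\eqref{eq:drift} therefore give
\begin{equation}\label{eq:gain}
 \frac1N\sum_i\Delta_i\le(1+\delta)\beta q\sqrt\sigma+CqR^{3/10}.
\end{equation}
Let $x=\eta/K$, so that $1+x\sim R/K$. Let $\lambda$ be the minimum of $-V_j''$ within distance $R/N$ of $\eta$. Then $\lambda\ge cK^{1/2}R^{-3/2}$. Write $Q=N^{-1}\sum V_j(\eta+\Delta_i)-V_j(\eta)$, and expand $V_j$ around $\eta$.

If some $|\Delta_i|$ exceeds $R/N$, then by concavity the remainder is at most $-\lambda R^2/(2N^3)\le-c\sqrt{KR}/N^3$. The linear term is at most $Cq\sqrt{NR}$ by~\eqref{eq:gain}, because $\sigma\le CNR$. So $Q\le0$ in this case. Otherwise~\eqref{eq:gain} yields
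\[
 Q\le q\sqrt k\,\cH\big((1+\delta)v_x(j/k,x),K\lambda\big)+CqR^{3/10}.
\]
The Hamiltonian here is always at most $C\sqrt{1+x}$. For $x$ in a bounded set it equals $\cH(v_x,-v_{xx})+O(\delta)+o(1)$. On the other hand, $V_{j+q}(\eta)-V_j(\eta)$ is $q\sqrt k$ times an average of $v_t(\cdot,x)$ over $[j/k,(j+q)/k]$. We now use the inequality for $v_t$, first for large $x$, and then for the remaining bounded range with small $\delta$. In all cases
\[
 V_{j+q}(\eta)-V_j(\eta)-Q\ge cq\sqrt k(1+x)\ge2R/k,
\]
which proves~\eqref{eq:bellman}.

\emph{Step 2.} Let $Y_i$ be the maximum of $(\bar G_j^i(y,y')-V_j(\eta^i(y,y')))^+$ over all subboxes with $y'\le k^5$. These variables are independent, and $\|Y_i\|_p\le k^{10/p}$.

By the Ray--Knight theorem, outside an event of probability $e^{-k^2}$ all fitting subboxes have $y_i'\le k^5$. This event contributes $o(1/k)$ to our $L^p$ estimate, since trivially $\|\bar G_{j+q}(r)\|_{2p}\le e^{Ck}$. On its complement, rounding outwards gives
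\[
 \bar G_{j+q}(r)\le\max_{\text{schedules}}\frac1N\sum_iV_j(\eta+\Delta_i)+\frac1N\sum_iY_i,
\]
and both sides of~\eqref{eq:bellman} are $O(k^5)$. So the failure of~\eqref{eq:bellman} also contributes $o(1/k)$. By Lemma~\ref{lem:average}, the average of the $Y_i$ is at most $N\le R/k$ plus a variable of norm $O(N^{-3/4})$. Thus
\begin{equation}\label{eq:stronger}
 \big\|\big(\bar G_{j+q}(r)-V_{j+q}(\eta(r))+R/k\big)^+\big\|_p\le N^{-1/2},\qquad r\le k^4.
\end{equation}

\emph{Step 3.} For $k^4<r\le k^5$, cut the box in time into $m\le2k$ independent boxes with integer lengths in $[k^4/2,k^4]$. Its value is at most the sum of their values. For every length $r'\ge k^4/2$, Lemma~\ref{lem:test}(i) gives
\[
 V_{j+q}(\eta(r'))=a\big((j+q)/k\big)r'+O(r'k^{-5/4}).
\]
So the sum of these terms over the pieces is $V_{j+q}(\eta(r))+o(r/k)$. The terms $R/k$ in~\eqref{eq:stronger} add up to at least $r/k$, which absorbs both this error and the threshold in Lemma~\ref{lem:average}. That lemma bounds the remaining norm by $Cm^{1/p}N^{-1/2}\le1$, and the induction is complete.
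\end{proof}

\subsection{The lower bound}

We state the inductive step without reference to $k$, because we also need it for boxes that are much shorter than $K$. By homogeneity it applies equally to $G$ and to $\bar G$.

\begin{lemma}\label{lem:step}
For every $A\ge1$ there is $r_0$ with the following property. Let $r\ge r_0$ be an integer, $r^{1/500}\le2^q\le r^{1/50}$, $A^{-1}\le\sigma r^{-2/3}\le A$ and $w>0$. Let $f$ be smooth on $[r/4,4r]$, with $f\le wr^2$ and $|f^{(l)}|\le Awr^{1-l}$ for $l=1,2,3$. If
\[
 \|(f(\eta(r'))-G_j(r'))^+\|_p\le Aw\qquad\text{for all integers }r'\in[r/2,2r],
\]
then
\[
 \big\|\big(f(\eta(r))+q\cL^\sigma f(r)-A^{-1}wqr^{1/3}-G_{j+q}(r)\big)^+\big\|_p\le w.
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:tanaka} with $R=r$, and let $\phi\in\cP_q$ maximize $W^r$ subject to $D(\phi)\le q\sigma^2$. Its slopes are at most $\sqrt{Nq}\,\sigma=o(r)$ in absolute value. Hence $t_i=\gamma_0(rx_i+\phi(x_i))$ is a schedule with profile $\phi$. By~\eqref{eq:slope}, rounding inwards gives subboxes with lengths in $[r/2,2r]$.

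Fix $\delta>0$. By Lemma~\ref{lem:gauss}, with overwhelming probability $2W^r(\phi)=(1+O(\delta))\beta q\sqrt\sigma$. The same lemma shows that $D(\phi)\ge(1-\delta)q\sigma^2$, since the smaller ball has a smaller maximum. From~\eqref{eq:slope} and~\eqref{eq:drift} we obtain
\[
 \frac1N\sum_i\Delta_i=(1+O(\delta))\beta q\sqrt\sigma,\qquad\frac1N\sum_i\Delta_i^2=(1+O(\delta))q\sigma^2,\qquad\max_i|\Delta_i|=o(r).
\]
For small $\delta$ and large $r$, Taylor's formula now gives
\[
 \frac1N\sum_if(\eta(r)+\Delta_i)\ge f(\eta(r))+q\cL^\sigma f(r)-(2A)^{-1}wqr^{1/3}.
\]
The left hand side is at most $G_{j+q}(r)+N^{-1}\sum Y_i$, where $Y_i$ is the maximum of $(f(\eta^i)-G_j^i)^+$ over the subboxes with $y'\le3Nr$ and length in $[r/2,2r]$. The $Y_i$ are independent and $\|Y_i\|_p\le Awr^{3/p}$. By Lemma~\ref{lem:average}, their average is at most $wN=o(wr^{1/3})$ plus a variable of norm $o(w)$. On the exceptional event the positive part in the assertion is $O(wr^2)$, because $G_{j+q}\ge0$. So this event also contributes $o(w)$.
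\end{proof}

\begin{proposition}\label{prop:lower}
We have $\sup_r\liminf_k\E\min\big(k^{-3\theta/2}G_k(r),\kappa_\theta\big)=\kappa_\theta$.
\end{proposition}

\begin{proof}
\emph{Step 1: boxes with length of order $K$.} Fix $T,a,x_0$ and take $v$ from Lemma~\ref{lem:test}(ii). We claim that, along allowed steps,
\[
 \|(V_j(\eta(r))-\bar G_j(r))^+\|_p\le1\qquad\text{for all integers }r\ge0.
\]
If $j=0$ or $r/K\notin J$, the left hand side vanishes for large $k$. For $r/K\in J$ we have
\[
 V_{j+q}(\eta(r))-V_j(\eta(r))=q\sqrt k\,(v_t+o(1)),\qquad\cL^{k\sigma}V_j(r)=\sqrt k\,\cL^\sigma v,
\]
with the derivatives of $v$ evaluated at $(j/k,r/K)$. The strict inequality for $v_t$ holds with a uniform gap, and $r$ is comparable to $k^{3/2}$. So Lemma~\ref{lem:step}, with $w=1$ and a large constant, gives the inductive step. Put $r_1=\lceil x_0K\rceil$. Since $G_j$ is increasing in $r$, it follows that
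\begin{equation}\label{eq:bulk}
 \|(aK-\bar G_j(r))^+\|_p\le1,\qquad Tk\le j\le k,\quad r\ge r_1.
\end{equation}

\emph{Step 2: short boxes.} Let $c_0=\beta^{4/3}/27$. For $\sigma=(\beta r)^{2/3}$ and $s\ge0$, differentiation in $r$ shows that
\begin{equation}\label{eq:lyap}
 \cL^\sigma(r^{2/3}+s)^{-1}\le-3c_0(r^{2/3}+s)^{-2}.
\end{equation}
Put $j_0=\lceil Tk+\log_2k\rceil$ and $s_j=c_0(j-j_0)^+$. With a constant $r_0$ to be chosen, define
\[
 F_j(r)=aK\Big(1-\frac{2r_0^{2/3}}{r^{2/3}}-\frac{2r_1^{2/3}}{r^{2/3}+s_j}\Big),\qquad w_j(r)=\tfrac32F_j'(r).
\]
We prove by induction on $j\in[Tk,k]$ that
\begin{equation}\label{eq:entrance}
 \|(F_j(\eta(r))-\bar G_j(r))^+\|_p\le w_j(r),\qquad1\le r<r_1.
\end{equation}
If $j\le j_0$ or $r<r_0$, then $F_j(\eta(r))\le0$, because $\eta(r)\le2r$. Otherwise choose $q$ as in Lemma~\ref{lem:step}. Then $j-q\ge Tk$. Take $f=F_{j-q}$, $w=w_j(r)$ and $\sigma=(\beta r)^{2/3}$.

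Since $q=o(r^{2/3})$, on $[r/4,4r]$ we have $w_{j-q}\le Cw$ and $|f^{(l)}|\le Cwr^{1-l}$. Also $f\le aK\le wr^2$. The last term in $F_j$ shows that $w\ge c(a,x_0)>0$. So the hypothesis of Lemma~\ref{lem:step} follows from the induction for $r'<r_1$, and from~\eqref{eq:bulk} for $r'\ge r_1$. It holds with a constant $A\ge1/c_0$ that does not depend on $r_0$ or $k$, and we choose $r_0$ large for this $A$. By~\eqref{eq:lyap} and the definition of $s_j$,
\[
 \cL^\sigma f(r)\ge3c_0wr^{1/3},\qquad F_j(\eta(r))-f(\eta(r))\le2c_0qwr^{1/3}.
\]
The lemma therefore yields~\eqref{eq:entrance}.

Now take $j=k$ and keep a large $r$ fixed. Since $F_k\le\kappa_\theta K$, we get
\[
 \liminf_k\E\min(\bar G_k(r)/K,\kappa_\theta)\ge a\Big(1-C(r_0/r)^{2/3}-\frac{2x_0^{2/3}}{c_0(1-T)}\Big).
\]
Let first $r\to\infty$, then $x_0\to0$, then $a\uparrow\kappa_\theta T^{3\theta/2}$, and finally $T\uparrow1$.
\end{proof}

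\subsection{The almost sure limit}

For a continuous path $\omega$, let $\varrho_T(\omega)=\max_{0\le s\le t\le T}(\omega(t)-\omega(s))$ be its largest rise up to time $T$.

\begin{theorem}\label{thm:bm}
Let $B$ be a Brownian motion with any starting point. Almost surely,
\[
 \lim_{k\to\infty}k^{-3\theta/2}\,\Gamma_k(\R,[0,T])=\kappa_\theta\,\varrho_T(B),
\]
locally uniformly in $T\ge0$.
\end{theorem}

\begin{proof}
We first show that a single upcrossing is as good as a long box. Start $B$ at zero, let $\tau$ be its hitting time of one, and set
\[
 U_k=k^{-3\theta/2}\Gamma_k([0,1),[0,\tau]),\qquad\alpha=\liminf_k\E\min(U_k,\kappa_\theta).
\]
Let $m=\lfloor\sqrt k\rfloor$ and cut the path at the hitting times of the levels $i2^{-m}$. This bounds $U_k$ from below by $1-o(1)$ times an average of $2^m$ independent copies of $\min(U_{k-m},\kappa_\theta)$. By Chebyshev's inequality and the Borel--Cantelli lemma, $\liminf U_k\ge\alpha$ almost surely.

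Given $\varepsilon>0$, choose $r$ such that the lower limit in Proposition~\ref{prop:lower} exceeds $\kappa_\theta-\varepsilon$. We modify the cutting as follows. At each level $i2^{-m}<1/2$, wait until the local time there has grown by $r2^{-m}$, and only then wait for the next level. The lower half of the strips now contributes independent copies of $G_{k-m}(r)$. So with probability tending to one, the normalized total is at least $(\kappa_\theta+\alpha)/2-\varepsilon$.

Excursions of height at least $1/2$ occur at rate one in local time. Hence, with probability at least $e^{-r/2}$, the path avoids the level one during all the additional waits, and then the procedure ends at $\tau$. Consequently
\[
 \alpha\ge\alpha+e^{-r/2}\big((\kappa_\theta-\alpha)/2-\varepsilon\big)^+.
\]
As $\varepsilon$ is arbitrary, $\alpha=\kappa_\theta$.

Now let $h$ be a fixed negative power of two, and consider the strips $[x,x+h)$ with $x\in h\Z$. By Proposition~\ref{prop:upper} and scaling, the normalized value of such a strip on any bounded time interval has upper limit at most $\kappa_\theta h$. This holds for the starting point $x$, and hence for every starting point by the strong Markov property. The levels at which an increasing barrier collects local time before $T$ lie in an interval of length $\varrho_T$, and only finitely many strips are visited. So the upper limit in the theorem is at most $\kappa_\theta(\varrho_T+2h)$.

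For the lower limit, choose a rational time close to the beginning of the largest rise. The successive first passage times of $h\Z$ after this time give at least $\varrho_T/h-3$ consecutive upcrossings before $T$. The first part of the proof applies simultaneously to the countably many upcrossings of this kind. So the lower limit is at least $\kappa_\theta(\varrho_T-3h)$. Let $h\to0$. The convergence is locally uniform because both sides increase in $T$ and the limit is continuous.
\end{proof}

\section{Limit theorems for price paths and random walks}\label{sec:appl}

\subsection{Typical price paths}

Let $S$ be the coordinate process on $C([0,\infty),\R)$. Vovk's outer measure of a set is the infimum of the initial capitals with which a countable sum of nonnegative simple capital processes can superhedge its indicator function. A property holds for \emph{typical price paths} if it fails only on a set of outer measure zero. Such a set is also null for the variant of the outer measure used in~\cite{PP}.

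We need two known results. First, for typical price paths the discrete local times along the dyadic Lebesgue partitions converge locally uniformly to a continuous limit $L_t(S,u)$, and
\[
 L_t(S,u)=(S_t-u)^--(S_0-u)^-+\int_0^t\1_{\{S_s<u\}}\dd S_s
\]
for all $t$ and $u$, where the integral is a limit of Riemann sums~\cite{PP}. Under the Wiener measure $L=\ell/2$.

Second, call a set $E$ time-superinvariant if $\omega\circ f\in E$ implies $\omega\in E$ for all continuous increasing $f$ with $f(0)=0$. If such a set is measurable and all its paths have the same initial value, then its outer measure equals its Wiener measure \cite[Theorem~3.1]{Vo}.

Let $\mathcal B_n$ be the set of increasing step functions from $[0,T]$ to $2^{-n}\Z$. For $b\in\mathcal B_n$ we define $L_T(S,b)$ and $\int_0^T\1_{\{S_t<b(t)\}}\dd S_t$ by adding the corresponding increments over the intervals on which $b$ is constant.

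\begin{theorem}\label{thm:typical}
Typical price paths with a given initial value satisfy, for all $T\ge0$,
\[
 \lim_{n\to\infty}n^{-3/2}\sup_{b\in\mathcal B_n}L_T(S,b)
 =\lim_{n\to\infty}n^{-3/2}\sup_{b\in\mathcal B_n}\int_0^T\1_{\{S_t<b(t)\}}\dd S_t
 =\frac{\beta^2z_*}8\,\varrho_T(S).
\]
\end{theorem}

\begin{proof}
Call a path good if its discrete local times converge locally uniformly to a continuous limit and the assertion about $L_T(S,b)$ holds for all $T$. It suffices to consider rational $T$ and rational jump times, so the set of good paths is measurable. The discrete local times of $\omega\circ f$ at time $t$ are those of $\omega$ at time $f(t)$. Hence $\omega\circ f$ is good whenever $\omega$ is, and the bad paths with the given initial value form a time-superinvariant set. Its Wiener measure is zero by Theorem~\ref{thm:bm} and Proposition~\ref{prop:explicit}, so it is a null set.

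Neither functional changes if we truncate $b$ at two integers which strictly enclose the range of $S$ on $[0,T]$. The variation of $b$ is then bounded uniformly in $n$, and so is the sum of the boundary terms in Tanaka's formula. Therefore the two limits agree.
\end{proof}

\subsection{Longest increasing subsequences}

Let $(Z_i)$ be a random walk started at zero, whose steps have mean zero, variance $\nu^2>0$ and a finite eighth moment. Let $\Lambda_n$ be the length of the longest weakly increasing subsequence of $Z_0,\dots,Z_{n-1}$. We consider two cases.
\begin{enumerate}
\item[(A)] The steps are integers and generate the group $\Z$. Here we set $\theta=1$.
\item[(B)] The steps have a density which is bounded away from zero on some interval. Here we set $\theta=1/2$.
\end{enumerate}
Throughout, $k=\lfloor\log_4n\rfloor$, and a \emph{cell} is an interval $[x,x+1)$ with $x\in\Z$.

We attach regeneration times to each cell. In case (A) they are the visits to $x$. In case (B) we may rescale the walk, which does not change $\Lambda_n$, so that its step density $f$ is at least $c_1>0$ on an interval $[z_0-1,z_0+1]$. If $Z_{i-1}+z_0$ and $Z_i$ both lie in the cell, we declare $i$ a regeneration time with probability $c_1/f(Z_i-Z_{i-1})$. At such a time $Z_i$ is uniform on the cell and independent of the earlier positions.

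The walk is recurrent, so these times cut it into independent, identically distributed \emph{cycles}, after an initial incomplete one. Let $\mu$ be the mean number of visits to the cell in a cycle. Since the invariant measure of a Harris recurrent chain is unique up to a factor, the mean occupation measure of a cycle is $\mu$ times counting measure in case (A), and $\mu$ times Lebesgue measure in case (B).

By the local limit theorem, a walk within distance $y\ge1$ of the cell regenerates within $Cy^2$ steps with probability at least $c/y$. This has two consequences, both uniform in the starting point. The number of visits to the cell before the next regeneration has exponential tails. The expected number of steps spent within distance $y$ of the cell before that time is at most $Cy^3$.

Let $\mathcal N_n$ be the maximum of $\sum_xN_x^\theta$ over all divisions of $\{0,\dots,n-1\}$ into consecutive, possibly empty windows indexed by $x\in\Z$. Here $N_x$ counts the visits to $[x,x+1)$ in the window with index $x$. In case (A) we have $\Lambda_n=\mathcal N_n$.

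\begin{lemma}\label{lem:counts}
The variables $\mathcal N_n/(\sqrt n\,k^{3\theta/2})$ converge in law to $\nu^{1-2\theta}\kappa_\theta\,\varrho_1(B)$.
\end{lemma}

\begin{proof}
We use Skorokhod's embedding $Z_i=B_{T_i}$. Thus $T_i$ is the first exit time after $T_{i-1}$ from $Z_{i-1}+(-a_i,b_i)$, where the pairs $(a_i,b_i)$ are independent, identically distributed, and independent of $B$. We have $\E T_1=\nu^2$, and the widths $\delta_i=a_i+b_i$ have seven moments. Put $h=k^{1/5}$, and let $\tilde\ell^x$ be the local time collected during steps with $\delta_i\le h$.

The mean of $\ell^x$ over a cycle is $\mu\int\E\ell^z_{T_1}\dd z=\mu\nu^2$. In case (A) we use here that $z\mapsto\E\ell^z_{T_1}$ is affine between integers.

Given the past and $(a_i,b_i)$, the local time at $x$ in step $i$ vanishes unless $\delta_i\ge|Z_{i-1}-x|$, and it is dominated by an exponential variable with mean $\delta_i/2$. Let $Y_i=\exp(\tilde\ell^x[T_{i-1},T_i]/(2h))-1$. The conditional mean of $Y_i$ given the past is then at most $Ch^{-1}(1+|Z_{i-1}-x|)^{-6}$. So from any starting point, the expected sum of the $Y_i$ up to the next regeneration is at most $C/h\le1/2$. Expanding $\prod(1+Y_i)$ and using the Markov property, we obtain $\E\exp(\tilde\ell^x/(2h))\le2$ for a complete or incomplete cycle.

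The local times in successive cycles are $1$-dependent. We apply Chernoff's bound to the visits and to the local times in runs of consecutive cycles, treating even and odd cycles separately. The lower tails need only nonnegativity, and for the upper tail of $\tilde\ell^x$ we use an exponent of order $\varepsilon/h^2$. There are $O(n^3)$ relevant runs with $|x|\le n$, and a window meets at most two cycles which it does not contain. So with probability tending to one, for all cells and all windows in $[0,T_n]$,
\begin{equation}\label{eq:compare}
 \nu^2N_x\le(1+\varepsilon)\ell^x+Ck,\qquad\tilde\ell^x\le(1+\varepsilon)\nu^2N_x+Ckh^2.
\end{equation}
The number of visited cells is of order $\sqrt n$ in probability, and $kh^2=o(k^{3/2})$. Hence the additive errors are negligible. Since $T_n/n\to\nu^2$, Theorem~\ref{thm:bm} and Brownian scaling prove the lemma, provided that $\ell$ may be replaced by $\tilde\ell$ along an optimal barrier.

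To check this, choose a barrier that maximizes $\sum_x(\ell^x)^\theta$ on $[0,(1-\varepsilon)\nu^2n]$, as a function of $B$ alone. Using an independent random variable, sample a time $\Theta$ from the normalized local time along this barrier. For $d\ge1$, let $Q(d)$ count the $i\le n$ for which $T_{i-1}\le\Theta$ and $B$ oscillates by at most $d$ on $[T_{i-1},\Theta]$. These indices are consecutive, and during them the walk stays in an interval of length $d$. The longest such stay before time $n$ has mean at most $Cd^2k$, so $\E Q(d)\le Cd^2k$. As $\delta_i$ is independent of $(B,\Theta,T_{i-1})$, summing over powers of two gives
\[
 \P\big(\Theta\text{ lies in a step }i\le n\text{ with }\delta_i>h\big)\le\sum_{d=2^l>h}\P(\delta_1>d/2)\,\E Q(d)\le Ck\,\E[\delta_1^2;\delta_1>h/2].
\]
This tends to zero because $k=h^5$ and $\E\delta_1^7<\infty$. The total local time along the barrier is $O(\sqrt n\,k^{3/2})$ in probability, by Theorem~\ref{thm:bm} with $\theta=1$. Hence $\sum_x(\ell^x-\tilde\ell^x)=o(\sqrt n\,k^{3/2})$ in probability. By H\"older's inequality, $\sum_x(\ell^x-\tilde\ell^x)^\theta=o(\sqrt n\,k^{3\theta/2})$ in probability, as required.
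\end{proof}

In case (B) we still have to order the visits within a cell. Let $\Pi(v)$ be the length of the longest increasing subsequence of a Poisson$(v)$ number of independent uniform variables. The law of large numbers of~\cite{LoS,VK} and the concentration inequality of~\cite{Ta} show that for every $\varepsilon>0$ there are $c,C$ with
\begin{equation}\label{eq:poisson}
 \P\big(|\Pi(v)-2\sqrt v|>\varepsilon\sqrt v+s\big)\le Ce^{-cs},\qquad v,s\ge0.
\end{equation}

\begin{lemma}\label{lem:ulam}
In case (B), let $Y_m$ be the length of the longest increasing subsequence of the first $m$ values of the walk in $[0,1)$. For every $\varepsilon>0$ there are $\lambda,C>0$ such that $\E\exp(\lambda|Y_m-2\sqrt m|)\le C\exp(\lambda\varepsilon\sqrt m)$ for all $m$ and all starting points.
\end{lemma}

\begin{proof}
For an interval $I\subseteq[0,1)$, let $Y_m(I)$ be the corresponding length for the values in $I$ during $m$ complete cycles. The initial cycle contributes a term with exponential tails. Outside an event of probability $Ce^{-cm}$, the first $m$ visits comprise between $(1-\varepsilon)m/\mu$ and $(1+\varepsilon)m/\mu$ cycles. Since $Y_m\le m$, it suffices to prove the assertion for $Y_m([0,1))-2\sqrt{\mu m}$.

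Let $n(I)$ be the number of visits to $I$ in one cycle. For small $\lambda_0>0$, the measure $A\mapsto\E[e^{\lambda_0n(I)}n(A)]$ on $I$ has no atoms. Its mass is at most $C|I|$, by the Markov property at the first visit to $I$. An increasing subsequence which uses $j$ cycles gives one point from each of them, in increasing order, and its length is at most the sum of their values $n(I)$. Hence
\begin{equation}\label{eq:apriori}
 \E e^{\lambda_0Y_m(I)}\le\sum_j\binom mj\frac{(C|I|)^j}{j!}\le\exp\big(C\sqrt{m|I|}\big).
\end{equation}
The time to the next regeneration is tight, uniformly over starting points in the cell, and the steps have no atoms. So the expected number of returns to $I$ within a cycle, given one visit, tends to zero with $|I|$. Thus a cycle meets $I$ with probability $(1+o(1))\mu|I|$, and it does so more than once with probability $o(|I|)$. The first points in $I$ of different cycles are independent with the same nonatomic law. It follows that
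\begin{equation}\label{eq:local}
 Y_m(I)\Rightarrow\Pi(\mu v)\qquad\text{whenever }|I|\to0\text{ and }m|I|\to v.
\end{equation}
By~\eqref{eq:apriori}, exponential moments of order less than $\lambda_0$ converge as well.

Fix a large $M$. Split the cycles into $L=\lceil\sqrt m/M\rceil$ consecutive batches of almost equal size. For the lower bound, split $[0,1)$ into $L$ equal intervals and use the $l$-th interval in the $l$-th batch. The contributions are independent and nonnegative, and they converge in law to $\Pi(\mu M^2)$. For large $M$, Chernoff's bound gives $\P(Y_m([0,1))<(2-\varepsilon)\sqrt{\mu m})\le Ce^{-c\sqrt m}$.

For the upper bound, split $[0,1)$ into $\lceil\sqrt m\rceil$ equal intervals. The part of an increasing subsequence in batch $l$ is covered by $d_l$ consecutive intervals, where successive ranges share one interval. Thus $\sum d_l\le\lceil\sqrt m\rceil+L$, and there are at most $\exp(C\sqrt m\,M^{-1}\log M)$ such patterns. If $d_l\le M^3$ and $m$ is large, then~\eqref{eq:poisson} and~\eqref{eq:local} bound the exponential moment of order $\lambda$ for batch $l$ by $C\exp(\lambda(2+\varepsilon)\sqrt{\mu Md_l})$. Here $\lambda$ and $C$ do not depend on $M$. If $d_l>M^3$, then~\eqref{eq:apriori} gives the bound $\exp(Cd_l/M)$. Multiply these bounds, apply the Cauchy--Schwarz inequality to $\sum\sqrt{d_l}$, and sum over the patterns. For large $M$ this yields
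\[
 \E\exp\big(\lambda Y_m([0,1))\big)\le C\exp\big(\lambda(2+2\varepsilon)\sqrt{\mu m}\big).
\]
The two bounds imply the claim after decreasing $\lambda$ and renaming $\varepsilon$.
\end{proof}

\begin{theorem}\label{thm:lis}
With $\kappa_{1/2}$ as in~\eqref{eq:kappa}, we have
\begin{align*}
 \frac{\Lambda_n}{\sqrt n\,(\log_4n)^{3/2}}&\Longrightarrow\frac{\beta^2z_*}{4\nu}\,\max_{t\le1}|B_t|&&\text{in case (A)},\\
 \frac{\Lambda_n}{\sqrt n\,(\log_4n)^{3/4}}&\Longrightarrow2\kappa_{1/2}\,\max_{t\le1}|B_t|&&\text{in case (B)},
\end{align*}
and all moments converge. In both cases $\Lambda_n/\E\Lambda_n\Rightarrow\sqrt{2/\pi}\,\max_{t\le1}|B_t|$.
\end{theorem}

\begin{proof}
By L\'evy's theorem, $\varrho_1(B)$ has the law of $\max_{t\le1}|B_t|$, whose mean is $\sqrt{\pi/2}$. In case (A), the convergence in law follows from Lemma~\ref{lem:counts} and Proposition~\ref{prop:explicit}.

In case (B), put $H=\lceil\sqrt{nk}\rceil$. With probability tending to one the walk stays in $[-H,H]$ up to time $n$. Given nonnegative integers $(n_x)_{|x|\le H}$, go through the cells in increasing order, and at stage $x$ wait for the next $n_x$ visits to $[x,x+1)$. Let $Y^x$ be the length of the longest increasing subsequence of these visits. Then $\Lambda_n=\max\sum Y^x$ and $\mathcal N_n=\max\sum\sqrt{n_x}$, where both maxima run over the sequences for which the procedure ends before time $n$. By Lemma~\ref{lem:ulam} and the strong Markov property,
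\[
 \E\sum_{(n_x)}\exp\Big(\lambda\sum_x\big(|Y^x-2\sqrt{n_x}|-2\varepsilon\sqrt{n_x}\big)\Big)\le\Big(C\sum_{m\ge0}e^{-\lambda\varepsilon\sqrt m}\Big)^{2H+1}.
\]
So $|\Lambda_n-2\mathcal N_n|\le2\varepsilon\mathcal N_n+CH$ with probability tending to one. Since $H=o(\sqrt n\,k^{3/4})$, Lemma~\ref{lem:counts} gives the convergence in law.

Finally, as observed in~\cite{ABP}, restarting the walk whenever an increasing subsequence of length $m$ has been completed gives $\P(\Lambda_n\ge jm)\le\P(\Lambda_n\ge m)^j$. Tightness of the normalized variables therefore implies uniform exponential tails, and the moments converge.
\end{proof}

\begin{remark}
We have no closed form for $\beta$, and $\kappa_{1/2}/\beta$ is identified only as the value of the control problem~\eqref{eq:kappa}. The eighth moment is used only in Lemma~\ref{lem:counts}, to discard the Brownian local time accumulated during long steps. We expect that a finite variance suffices for Theorem~\ref{thm:lis}, but our proof does not show this.
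\end{remark}

\end{document}
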